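\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\B}{\mathbf{B}^0}
\newcommand{\eps}{\varepsilon}
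\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bs}{Bs}

\begin{document}

\title[Test ideals and arbitrary ample divisors]{Effective global generation of test ideals in mixed characteristic for arbitrary ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal integral scheme, projective over a complete local ring of residue characteristic $p>0$, with closed fiber of dimension $n$. Hacon, Lamarche and Schwede showed that $+$-test ideals on $X$ become globally generated after an adjoint twist by $n$ copies of a globally generated ample divisor. We treat ample divisors $L$ that need not have any sections. If $(X,\Delta_0)$ has trivial test ideal and $aL-K_X-\Delta_0$ is nef, then $(4n)^{4n}a$ copies of $L$ suffice, and this multiple of $L$ is very ample. The bound does not depend on $p$, the base ring, the volume of $L$ or the singularities. For perfect residue fields we prove a pointwise version for arbitrary pairs, and we show that it can fail at the points it excludes. We also obtain an effective rationality theorem in every dimension.
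\end{abstract}
\maketitle

\section{Introduction}

In characteristic zero, effective results about an ample divisor $L$ need no prior knowledge of its sections. If $(X,\Delta_0)$ is a projective klt pair of dimension $n$ and $aL-K_X-\Delta_0$ is nef and big, then a multiple of $L$ depending only on $n$ and $a$ is base point free \cite{Kol93}. Together with Nadel vanishing, this makes every multiplier ideal on $X$ globally generated after an adjoint twist by a bounded multiple of $L$.

In characteristic $p>0$, the global generation theorems of \cite{Smi97,Kee08,Sch14,Mus13} start from an ample divisor that is already globally generated. One cannot simply delete this assumption. For every $m$, Gu, Zhang and Zhang found a smooth surface $S$ and an ample divisor $A$ such that $|K_S+mA|$ has a base point \cite{GZZ22}.

Now let $X$ be normal, integral and projective over a complete Noetherian local ring $(R,\fm,k)$ with $\operatorname{char}k=p>0$, and let $n=\dim X_\fm\geq1$. By a \emph{pair} $(X,\Delta)$ we mean that $\Delta\ge0$ is a $\bQ$-divisor and $K_X+\Delta$ is $\bQ$-Cartier. Hacon, Lamarche and Schwede attach to a pair a test ideal $\tau_+(\cO_X,\Delta)$. Their main theorem \cite[Theorem B, Corollary 6.2]{HLS} says that
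\begin{equation}\label{eq.gen}
\tau_+(\cO_X,\Delta)\otimes\cO_X(M+mL)\ \text{ is generated by }\ \B(X,\Delta,\cO_X(M+mL))
\end{equation}
for $m\geq n$, provided that $M$ is Cartier, $M-K_X-\Delta$ is big and semi-ample, and $L$ is ample \emph{and globally generated}. Over a DVR, \cite[Theorem B]{BMP24} allows $M-K_X-\Delta$ to be nef and big for a perturbed test ideal, but $L$ is still globally generated.

Our main result replaces the global generation of $L$ by the numerical hypothesis in Koll\'ar's theorem. Throughout we set
\[
c_n=(4n)^{4n}.
\]

\begin{theoremA}
Let $(X,\Delta_0)$ be a pair with $\tau_+(\cO_X,\Delta_0)=\cO_X$. Let $L$ be an ample Cartier divisor and $a\geq1$ an integer such that $aL-K_X-\Delta_0$ is nef. Then for every $m\geq c_na$:
\begin{enumerate}
\item \eqref{eq.gen} holds for every pair $(X,\Delta)$ and every Cartier divisor $M$ such that $M-K_X-\Delta$ is nef;
\item $mL$ is very ample.
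\end{enumerate}
\end{theoremA}

The hypothesis on $(X,\Delta_0)$ is the analog of klt. It holds when $X$ is regular and $\Delta_0=0$, however singular or non-reduced the closed fiber is, and for strongly $F$-regular pairs over an $F$-finite field \cite[Proposition 4.24, Theorem 4.25]{HLS}. When $k$ is perfect we need no hypothesis on the singularities.

\begin{theoremB}
Suppose that $k$ is perfect. Let $(X,\Delta_0)$ be any pair, and let $L$, $a$, $m$, $\Delta$, $M$ be as in Theorem A. Then \eqref{eq.gen} holds at every closed point that does not lie on a curve contained in $X_\fm\cap V(\tau_+(\cO_X,\Delta_0))$.
\end{theoremB}

One would like to have \eqref{eq.gen} at all points, as in \cite{HLS}. Example \ref{ex.sharp} shows that this is false for any bound depending only on $n$ and $a$, even if $X$ is regular, $\Delta=\Delta_0$ has smooth support, $n=2$ and $a=1$.

Both theorems rest on a numerical form of \eqref{eq.gen}, valid for all pairs. Here $\eps$ denotes the Seshadri constant on the geometric closed fiber.

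\begin{theoremC}
Let $(X,\Delta)$ be a pair and $M$ a Cartier divisor such that $N=M-K_X-\Delta$ is ample. If $x$ is a closed point with $\eps(N;x)>n$, then $\B(X,\Delta,\cO_X(M))$ generates $\tau_+(\cO_X,\Delta)\otimes\cO_X(M)$ at $x$.
\end{theoremC}

The bound is sharp on projective space. A globally generated ample divisor has Seshadri constant at least $1$, so Theorem C recovers the theorem of \cite{HLS} when $M-K_X-\Delta$ is ample. Criteria of this kind go back to Demailly \cite{Dem92}. They were proved over fields of positive characteristic in \cite{MS14,Mur19}, and there is a mixed characteristic version in \cite[Theorem 7.11]{BMP23}, whose bound at a regular point is $\dim X$.

The number $a$ can be eliminated by passing to an adjoint divisor.

\begin{corollaryD}
Suppose that $\tau_+(\cO_X,\Delta_0)=\cO_X$ and that $r(K_X+\Delta_0)$ is Cartier, $r\geq1$. Let $L$ be an ample Cartier divisor and $t\geq0$ the least real number such that $K_X+\Delta_0+tL$ is nef. Then $t<c_n$, and $rt$ is a rational number with numerator at most $rc_n$. If $r=1$, then Theorem A holds with $a=1$ for the ample divisor $K_X+\Delta_0+c_nL$. In particular, $c_n(K_X+c_nL)$ is very ample whenever $X$ is regular.
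\end{corollaryD}

For strongly $F$-regular pairs over an algebraically closed field, the rationality of $t$ is due to Cascini, Tanaka and Xu \cite{CTX15}. Effective very ampleness in characteristic $p$ was proved for smooth surfaces in \cite{DCF15}, and for certain singular surfaces, with bounds depending on the Cartier index, in \cite{Wit17}. For smooth varieties over an algebraically closed field, Murayama conjectured that some $e(n)K_X+f(n)L$ is always free \cite{Mur24}; see \cite{Ros26} for related results in dimension at most three. Corollary D gives such a statement for singular schemes and in mixed characteristic.

We outline the argument and its sources. For Theorem C we use a Koszul complex on $X^+$ and Bhatt's vanishing theorem, as \cite{HLS} does. We apply it to $p^e$-th roots of sections, after multiplying a local cohomology class by a maximal monomial in these roots; compare the cutting of $F$-pure centers in \cite{CTX15}. The same device yields the main new ingredient, a subadjunction theorem. It bounds the canonical class of a component $Z$ of a base locus in the closed fiber, in the spirit of $F$-adjunction \cite{Sch09}, although $X$ need not have a Frobenius. At a general point of $Z$ we then run a gap argument modeled on \cite{EKL95,ELN96}, with test ideals in place of differential operators. All the twists involved have size proportional to the inverse of the unknown Seshadri constant. This lets the estimate close on itself, as in Demailly's bootstrap \cite{Dem93}. Finally, following \cite{Kol93}, we lower the dimension of the base locus one step at a time. Only general points of each $Z$ are used, which is why the singularities of $X$ do not enter the bound.

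\section{Preliminaries}

\begin{setting}\label{setting}
Let $(R,\fm,k)$, $X$ and $n$ be as in the introduction, and let $d=\dim X$. We replace $R$ by $H^0(X,\cO_X)$, which does not affect our statements. Closed points of $X$ lie in $X_\fm$, and their local rings have dimension $d$. A divisor is nef or ample exactly when its restriction to $X_\fm$ is. We fix finitely many generators $g_j$ of $\fm$, one of which is $p$ (possibly $p=0$ in $R$). The letter $q$ denotes a power of $p$, and $T[I]$ denotes the submodule of $T$ killed by an ideal $I$. When working at finitely many points, we trivialize line bundles near those points without comment.
\end{setting}

\subsection{Vanishing on $X^+$}
Let $X^+$ be the normalization of $X$ in an algebraic closure of $K(X)$. A $\bQ$-Cartier $\bQ$-divisor $N$ defines a line bundle on $X^+$, and we write $\cO^+(N)$ for its pushforward to $X$. A $q$-th root of a section of $\cO^+(N)$ is a section of $\cO^+(N/q)$. The ring $R^+=H^0(X,\cO^+)$ is an absolute integral closure of $R$.

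We write $H^i_\fm(-)$ for cohomology on $X$ with supports in $X_\fm$. Bhatt's theorem (\cite{Bha20}, \cite[Corollary 3.7]{BMP23}, \cite[Theorem 2.2]{HLS}), applied to a finite cover of $X$ and to $\Spec\cO_{X,x}$, gives
\begin{equation}\label{eq.van}
H^i_\fm(\cO^+(-N))=0\quad\text{and}\quad H^i_x(\cO^+(-N))=0\qquad\text{for } i<d,
\end{equation}
for every ample $N$ and every closed point $x$.

\subsection{Duality and $+$-stable sections}
Let $E_R$ be the injective hull of $k$ and $\tr\colon H^d_\fm(\omega_X)\to E_R$ the trace. For a quasi-coherent sheaf $\cF$, the map $\phi\mapsto\tr\circ H^d_\fm(\phi)$ is an isomorphism
\begin{equation}\label{eq.dual}
\Hom_X(\cF,\omega_X)\cong\Hom_R(H^d_\fm(\cF),E_R).
\end{equation}
For coherent $\cF$ this follows from \cite[Lemma 2.1]{HLS}, and the general case follows by taking colimits.

Let $(X,\Delta)$ be a pair, $M$ a Cartier divisor and $N=M-K_X-\Delta$, so that $\omega_X(-M)\subseteq\cO^+(-N)$. By \eqref{eq.dual}, the definition \cite[Definition 3.2]{HLS} reads as follows: $\B(X,\Delta,\cO_X(M))$ consists of those $s\in H^0(X,\cO_X(M))$ for which the map $s\colon\omega_X(-M)\to\omega_X$ extends to an $\cO_X$-linear map $\cO^+(-N)\to\omega_X$. For $M$ sufficiently ample these sections generate $\tau_+(\cO_X,\Delta)\otimes\cO_X(M)$ \cite[Lemma 4.17]{HLS}.

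For a closed point $x$, put $E_x=H^d_x(\omega_X)$. Since $X$ is normal, this is an injective hull of the residue field of $\cO_{X,x}$. Hence every ideal $J\subseteq\cO_{X,x}$ is the annihilator of $E_x[J]$. The inclusion above induces a map
\[
\iota\colon E_x\longrightarrow H^d_x(\cO^+(-N)),
\]
whose kernel does not depend on $M$.

\subsection{Seshadri constants}
Let $x$ be a closed point, and choose a point $\bar x$ of $X_{\bar k}=X\times_R\bar k$ above it. For $N$ nef, set
\[
\eps(N;x)=\inf_C\frac{N\cdot C}{\mult_{\bar x}C},
\]
where $C\subseteq X_{\bar k}$ runs over the integral curves through $\bar x$. This does not depend on the choice of $\bar x$, and it does not decrease when a nef divisor is added to $N$. If a section of $hL$ on $X_{\bar k}$ vanishes at $\bar x$ but not identically on $C$, then
\begin{equation}\label{eq.curve}
hL\cdot C\geq\mult_{\bar x}C.
\end{equation}
In particular, $\eps(L;x)\geq1/h$ if $hL$ is ample and globally generated.

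\section{Global generation via Seshadri constants}

Let $\Sigma$ be a finite set of closed points. We write $\cO_\Sigma$ for its semilocal ring and $\cO^+_\Sigma$ for the corresponding localization of $\cO^+$.

\begin{lemma}\label{lem.roots}\leavevmode
\begin{enumerate}
\item If $\theta,b_1,\dots,b_s\in\cO_\Sigma^+$ and $\theta^q\in(p,b_1,\dots,b_s)$, then $\theta\in(p^{1/q},b_1^{1/q},\dots,b_s^{1/q})$.
\item For every ideal $I\subseteq\cO_\Sigma$ there is an integer $c$ such that $I^{nq+c}\subseteq I^{[q]}+\fm\cO_\Sigma$ for all $q$. Here $I^{[q]}$ is generated by the $q$-th powers of the elements of $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\theta^q\equiv\sum a_ib_i$ modulo $p$, and let $\theta'=\sum a_i^{1/q}b_i^{1/q}$. Then $(\theta-\theta')^q\in p\cO_\Sigma^+$. As $\cO^+_\Sigma$ is a normal domain, $\theta-\theta'\in p^{1/q}\cO^+_\Sigma$.

(b) We may check this in the local rings of $X_\fm$, which have characteristic $p$ and dimension at most $n$. After a faithfully flat extension with infinite residue field, the image of $I$ has a reduction $J$ with at most $n$ generators. For some $c$ independent of $q$ we then have $I^{nq+c}\subseteq J^{nq}\subseteq J^{[q]}$.
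\end{proof}

\begin{lemma}\label{lem.gamma}
Let $I\subseteq\cO_\Sigma$ be an ideal containing $\fm$, and let $T\subseteq H^d_\Sigma(\cO^+(-N))$ be a nonzero $\cO_\Sigma$-submodule killed by $I$. Let $A$ be a Cartier divisor, and let $f_1,\dots,f_r\in H^0(X,\cO_X(A))$ have germs in $I^u$, where $u\geq1$. Fix $\lambda>n/u$. Then for all $q\gg0$ there are a rational number $\mu\geq0$ with $\mu+r/q<\lambda$ and a section $\gamma\in H^0(X,\cO^+(\mu A))$ such that $\gamma T$ is nonzero and is killed by all the $g_j^{1/q}$ and all the $f_i^{1/q}$.
\end{lemma}
\begin{proof}
Each $g_j$ kills $T$, so there is a monomial $\gamma_0$ in the $g_j^{1/q}$ of maximal degree with $\gamma_0T\neq0$. Then $\gamma_0T$ is killed by $I$ and by the $g_j^{1/q}$. If $\alpha$ is a multi-index with $u|\alpha|\geq nq+c$, then $f^\alpha\in I^{[q]}+\fm\cO_\Sigma$ by Lemma \ref{lem.roots}(b). By Lemma \ref{lem.roots}(a), $f^{\alpha/q}$ then kills $\gamma_0T$.

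Choose $\alpha$ with $|\alpha|$ maximal such that $f^{\alpha/q}\gamma_0T\neq0$. Put $\gamma=f^{\alpha/q}\gamma_0$ and $\mu=|\alpha|/q$. Then $\mu<(n+c/q)/u$, so $\mu+r/q<\lambda$ for $q\gg0$.
\end{proof}

The factor $\gamma_0$ comes from $R^+$ and so has degree zero. This is why our bounds involve $n$ rather than $d$.

\begin{proposition}\label{prop.inj}
Let $N$ be an ample $\bQ$-Cartier $\bQ$-divisor, and consider the natural map
\[
\rho\colon H^d_\Sigma(\cO^+(-N))\longrightarrow H^d_\fm(\cO^+(-N)).
\]
\begin{enumerate}
\item Suppose that every $x\in\Sigma$ has residue field $k$ and satisfies $\eps(N;x)>n|\Sigma|$. Then $\rho$ is injective on the submodule killed by the ideal $I$ of $\Sigma$.
\item Suppose that $\Sigma=\{x\}$ for an arbitrary closed point $x$ with $\eps(N;x)>n$. Then $\ker\rho$ contains no nonzero $\cO_{X,x}$-submodule.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $\pi$ be the blowup of $I$, with exceptional Cartier divisor $Q=\sum_{x\in\Sigma}Q_x$. If $\widetilde C$ is the strict transform of an integral curve $C\subseteq X_\fm$, then $Q_x\cdot\widetilde C$ is the multiplicity of $C$ at $x$. Since $x$ is $k$-rational, this equals the multiplicity of the cycle $[C_{\bar k}]$ at $\bar x$. Hence $\pi^*N-sQ_x$ is nef for $0\le s\leq\eps(N;x)$. Averaging over $\Sigma$ shows that $\pi^*N-sQ$ is nef for some $s>n$. It is ample for small $s>0$, so $\pi^*N-tQ$ is ample for some rational $t>n$. Thus, for $l$ large and divisible, there are sections
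\[
f_1,\dots,f_r\in H^0(X,I^{tl}\otimes\cO_X(lN))
\]
whose common zero locus is $\Sigma$.

Let $\xi\neq0$ be killed by $I$. Apply Lemma \ref{lem.gamma} to $T=\cO_\Sigma\xi$ with $A=lN$, $u=tl$ and $\lambda=1/l$. Consider the Koszul complex $K^\bullet$ of $f_1^{1/q},\dots,f_r^{1/q}$, with terms
\[
K^j=\cO^+\big(-(1-\mu l-jl/q)N\big)^{\oplus\binom rj},\qquad 0\leq j\leq r.
\]
Each coefficient $1-\mu l-jl/q$ is positive. So \eqref{eq.van} gives
\[
H^d_*(K^\bullet)=\ker\big(H^d_*(K^0)\to H^d_*(K^1)\big)
\]
both for $*=\Sigma$ and for $*=\fm$. The complex is exact away from $\Sigma$, so $H^d_\Sigma(K^\bullet)\to H^d_\fm(K^\bullet)$ is an isomorphism. Now $\gamma\xi$ is a nonzero element of $H^d_\Sigma(K^\bullet)$, and its image is $\gamma\rho(\xi)$. Therefore $\rho(\xi)\neq0$.

(b) Note that the proof of (a) used neither the normality of $X$ nor the equality $R=H^0(X,\cO_X)$. Choose a finite extension $R\subseteq R'\subseteq R^+$, with residue field $k'$, such that all points of $X\times_RR'$ above $x$ have residue field $k'$. Let $X'\subseteq X\times_RR'$ be the image of $X^+$. It is integral and finite over $X$, with $X'^+=X^+$. Its closed fiber has dimension $n$, and its geometric closed fiber is a closed subscheme of $X_{\bar k}$. So $\eps(N;x')>n$ for every $x'\in X'$ above $x$.

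Suppose that $\xi\neq0$ and $\rho(\cO_{X,x}\xi)=0$. Since $\rho$ is $R^+$-linear, it kills $(\cO_{X,x}\otimes_RR')\xi$. This module has finite length, so it contains a nonzero element killed by the maximal ideal of some $x'\in X'$ above $x$. That element lies in the summand $H^d_{x'}(\cO^+(-N))$, contradicting (a) for $X'\to\Spec R'$.
\end{proof}

Theorem C is part (b) of the next result.

\begin{theorem}\label{thm.seshadri}
Let $(X,\Delta)$ be a pair and write $\tau=\tau_+(\cO_X,\Delta)$. Let $M$ be a Cartier divisor such that $N=M-K_X-\Delta$ is ample.
\begin{enumerate}
\item At every closed point $x$ we have $\ker\iota=E_x[\tau_x]$.
\item If $\eps(N;x)>n$, then $\B(X,\Delta,\cO_X(M))$ generates $\tau\otimes\cO_X(M)$ at $x$.
\item Let $z\neq z'$ be $k$-rational points outside $V(\tau)$ with $\eps(N;z)>2n$ and $\eps(N;z')>2n$. Then evaluation at $z$ and $z'$ is a surjection $H^0(X,\cO_X(M))\to k^2$.
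\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\eps(N;x)>n$, and let $J\subseteq\cO_{X,x}$ be the ideal generated by $\B(X,\Delta,\cO_X(M))$. If $\phi\colon\cO^+(-N)\to\omega_X$ extends the section $s$, then $s\xi=\phi(\iota\xi)$ for $\xi\in E_x$. Thus $\ker\iota\subseteq E_x[J]$. Conversely, if $J\xi=0$, then every $\phi$ kills $\cO_{X,x}\iota\xi$. By \eqref{eq.dual} this submodule lies in $\ker\rho$, so $\iota\xi=0$ by Proposition \ref{prop.inj}(b).

Hence $\ker\iota=E_x[J]$, and $J$ is the same for all $M$ with $\eps(N;x)>n$. Taking $M$ sufficiently ample shows that $J=\tau_x$. This proves (a) and (b).

For (c), let $\eta$ and $\eta'$ generate the socles of $E_z$ and $E_{z'}$. By (a) and Proposition \ref{prop.inj}(a), the space $k\eta\oplus k\eta'$ injects into $H^d_\fm(\cO^+(-N))$, and therefore into $H^d_\fm(\omega_X(-M))$. By \eqref{eq.dual}, the map $s\mapsto(s(z)\tr\eta,\ s(z')\tr\eta')$ from $H^0(X,\cO_X(M))$ to $E_R[\fm]^{2}\cong k^2$ is surjective.
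\end{proof}

\section{Subadjunction in the closed fiber}

\begin{setting}\label{setting2}
In addition to Setting \ref{setting}, we fix a pair $(X,\Delta_0)$, an ample Cartier divisor $L$ and an integer $a\geq1$ such that $aL-K_X-\Delta_0$ is nef. We write $\tau_0=\tau_+(\cO_X,\Delta_0)$.
\end{setting}

In this section $F$ denotes the absolute Frobenius of a scheme of characteristic $p$.

\begin{theorem}\label{thm.subadj}
Let $f_1,\dots,f_r\in H^0(X,\cO_X(hL))$, where $h\geq1$, and let $Z$ be an irreducible component of $X_\fm\cap V(f_1,\dots,f_r)$ with its reduced structure. Let $z\in Z$ be a closed point that lies on no other component and is outside $V(\tau_0)$. Then for every integer
\[
b>a+nh+\frac n{\eps(L;z)}
\]
there is an $\cO_Z$-linear map $F_*\cO_Z\to\cO_Z(bL)$ that does not kill $1$.
\end{theorem}
\begin{proof}
Let $\fp\subseteq\cO_{X,z}$ be the prime of $Z$. It is the radical of $(\fm,f_1,\dots,f_r)$, so $\fp^{q/p}\subseteq(\fm,f_1,\dots,f_r)$ for $q\gg0$. Put $N=bL-K_X-\Delta_0$ and
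\[
T=\iota(E_z[\fp])\subseteq H^d_z(\cO^+(-N)).
\]
By Theorem \ref{thm.seshadri}(a), $T\neq0$. Choose $\lambda>n$ with $b>a+\lambda h+n/\eps(L;z)$. Apply Lemma \ref{lem.gamma} with $I=\fp$, $A=hL$, $u=1$ and $q\gg0$, to obtain $\mu$ and $\gamma$. The divisor
\[
N'=N-\mu hL=(aL-K_X-\Delta_0)+(b-a-\mu h)L
\]
is ample, and $\eps(N';z)>n$. By Proposition \ref{prop.inj}(b), the submodule $\gamma T$ has nonzero image in $H^d_\fm(\cO^+(-N'))$. By \eqref{eq.dual} there is a map $\phi\colon\cO^+(-N')\to\omega_X$ with $\phi(\gamma T)\neq0$ in $E_z$.

Define an $\cO_X$-linear map
\[
\psi\colon\cO^+\longrightarrow\mathcal{H}om(\omega_X(-bL),\omega_X)=\cO_X(bL),\qquad \psi(\theta)(w)=\phi(\theta\gamma w).
\]
For $\theta\in\cO^+_z$ we have $\psi(\theta)E_z[\fp]=\phi(\theta\gamma T)$. The annihilator of $E_z[\fp]$ is $\fp$, so $\psi(1)\notin\fp$.

Suppose that $\theta^p\in\fp\cO_z^+$. Then $\theta^q\in(\fm,f_1,\dots,f_r)\cO^+_z$. By Lemma \ref{lem.roots}(a), $\theta$ lies in the ideal generated by the $g_j^{1/q}$ and the $f_i^{1/q}$. Hence $\theta\gamma T=0$, and $\psi(\theta)\in\fp$. This implication persists after localizing at $\fp$. Since $Z$ is integral, we conclude that for every local section $\theta$ of $\cO^+$,
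\begin{equation}\label{eq.kill}
\theta^p\in I_Z\cO^+\quad\Longrightarrow\quad\psi(\theta)|_Z=0.
\end{equation}

Now send the class in $\cO_Z$ of a local section $c$ of $\cO_X$ to $\psi(c^{1/p})|_Z$. As $p\in I_Z$, taking $p$-th powers is additive modulo $I_Z\cO^+$. So \eqref{eq.kill} shows that this rule is independent of the choices of $c$ and of its root, and that it is additive. It is $\cO_Z$-linear on $F_*\cO_Z$ because $c_0c^{1/p}$ is a $p$-th root of $c_0^pc$. Finally, it sends $1$ to $\psi(1)|_Z\neq0$.
\end{proof}

The next lemma transfers this to the geometric fiber. Some care is needed because $Z$ may be geometrically non-reduced and $k$ need not be $F$-finite.

\begin{lemma}\label{lem.geometric}
Let $Z$ be an integral projective $k$-scheme, $L$ a Cartier divisor on $Z$, and $Y$ the normalization of an irreducible component of $(Z_{\bar k})_{\mathrm{red}}$. Suppose that some $\cO_Z$-linear map $F_*\cO_Z\to\cO_Z(bL)$ does not kill $1$. Then there is a $\bQ$-divisor $\Theta\geq0$ on $Y$ with
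\[
K_Y+\Theta\sim_\bQ\frac{pb}{p-1}\,L|_Y.
\]
\end{lemma}
\begin{proof}
Let $\cM=\cO_Z(bL)$. Call an integral $Z$-scheme $Z'$ \emph{good} if there is an $\cO_{Z'}$-linear map $\psi\colon F_*\cO_{Z'}\to\cM_{Z'}$ with $\psi(1)\neq0$. By duality for Frobenius, such a map on $Y$ is a nonzero section of $\cO_Y((1-p)K_Y+pbL)$. So it suffices to show that $Y$ is good. Let $Z'$ be good and finite over $Z$. We make two observations.

First, the normalization of $Z'$ is good. Work on an affine chart $\Spec S$ where $\cM$ is trivial. Let $S^\nu$ be the normalization and $\fc$ the conductor, and extend $\psi$ to the fraction field. For $c\in\fc$ and $s\in S^\nu$ we have $s\psi(c)=\psi(s^pc)\in S$, so $\psi(\fc)\subseteq\fc$. Then $c\psi(s)=\psi(c^ps)\in\fc$. Thus $\psi(s)\fc\subseteq\fc$, and $\psi(s)\in S^\nu$.

Second, suppose that $Z'$ is normal. Let $k_0=H^0(Z',\cO_{Z'})$, and let $k_1=k_0(\alpha)$ be a simple finite extension. Since $k_0$ is algebraically closed in $K(Z')$, the scheme $Z_1=Z'\otimes_{k_0}k_1$ is integral. It is also good. Indeed, a $k_0$-linear retraction $k_1\to k_0$ gives an $\cO_{Z'}$-linear map $F_*\cO_{Z_1}\to F_*\cO_{Z'}\to\cM_{Z'}$ that does not kill $1$. By adjunction it lifts to an $\cO_{Z_1}$-linear map to $\mathcal Hom_{Z'}(\cO_{Z_1},\cM_{Z'})\cong\cM_{Z_1}$.

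For a finite extension $k\subseteq k'\subseteq\bar k$, let $Y(k')$ be the normalization of $Z$ in the compositum $k'K(Z)\subseteq K(Y)$. By the two observations, every $Y(k')$ is good. For $k'$ large we have $Y=Y(k')\otimes_{k'}\bar k$, and the coherent sheaf $F_*\cO_Y$ descends, together with its section $1$, to a coherent sheaf $\cF$ on $Y(k')$. The inclusion $\cF\to F_*\cO_Y$ lands in $F_*\cO_{Y(k'')}$ for some finite $k''\supseteq k'$. The composite $\cF\otimes_{k'}k''\to F_*\cO_{Y(k'')}\to\cM_{Y(k'')}$ does not kill $1$, and its base change to $\bar k$ shows that $Y$ is good.
\end{proof}

\section{Lower bounds for Seshadri constants}

\subsection{An estimate at smooth points}

\begin{proposition}\label{prop.smooth}
Let $(Y,\Theta)$ be a projective pair of dimension $e\geq1$ over an algebraically closed field of characteristic $p$. Let $L$ be an ample Cartier divisor and $\beta\geq0$ a number such that $\beta L-K_Y-\Theta$ is nef. Let $y\notin\Supp\Theta$ be a smooth closed point, and write $\eps=\eps(L;y)$. Then
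\[
1\leq e^{2e-1}\big(e+(\beta+1)\eps\big)^{e-1}\eps .
\]
\end{proposition}
\begin{proof}
Fix rational numbers $\delta>\eps$ and $\lambda\geq\beta+1+e/\eps$, and put $r=e\lambda\geq1$. By passing to the limit in $\delta$ and $\lambda$, it is enough to prove that
\begin{equation}\label{eq.goal}
1\leq(e\delta)^e\,r^{e-1}.
\end{equation}
This is clear if $L^e\leq(e\delta)^e$, so assume that $L^e>(e\delta)^e$.

\smallskip\noindent\emph{Step 1: a gap.}
For $1\leq i\leq e$, let $\mathcal D_i$ be the set of effective $\bQ$-divisors $D\sim_\bQ L$ with $\ord_yD\geq i\delta$. Let $B_i$ be the intersection of their supports. If $\pi$ is the blowup of $y$, with exceptional divisor $Q$, then counting conditions gives
\begin{equation}\label{eq.vol}
\vol(\pi^*L-i\delta Q)\geq L^e-(i\delta)^e>0.
\end{equation}
Thus $B_1\subseteq\dots\subseteq B_e\neq Y$. There is a curve $C\ni y$ with $L\cdot C<\delta\mult_yC$, and it must lie in $B_1$. Choose irreducible components $V_i$ of $B_i$ with $C\subseteq V_1\subseteq\dots\subseteq V_e$. Their dimensions lie between $1$ and $e-1$, so $V_i=V_{i+1}$ for some $i\leq e-1$. Call this subvariety $V$, and let $j=\dim V$. Since $y\in V$, the generic point of $V$ is a smooth point of $Y$ outside $\Supp\Theta$.

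\smallskip\noindent\emph{Step 2: $\ord_VD\geq1/r$ for every $D\in\mathcal D_{i+1}$.}
Suppose that $\ord_V(rD)<1$, and let $\tau=\tau_+(\cO_Y,\Theta+rD)$. This is the usual test ideal \cite[Theorem 4.25]{HLS}. Near $y$ write $rD=c\operatorname{div}(f)$. There $\tau$ is the smallest ideal with $f^{\lceil cq\rceil}\in\tau^{[q]}$ for $q\gg0$ \cite{BMS08}. Since $\ord_Vf^{\lceil cq\rceil}<q$ for $q\gg0$, the ideal $\tau$ does not vanish along $V$. On the other hand, by \cite[Proposition 3.3]{Mus13} or \cite[Lemma 4.13]{HLS},
\[
\ord_y\tau\geq r(i+1)\delta-e\geq(r+\lambda)i\delta .
\]
The second inequality holds because $r\delta-\lambda i\delta=(e-i)\lambda\delta\geq\lambda\delta\geq e$.

Let $w=\lfloor r+\lambda\rfloor$, so that $w-\beta-r>e/\eps$. Then $wL-K_Y-\Theta-rD$ is ample, with Seshadri constant greater than $e$ at $y$. By Theorem C, $\tau\otimes\cO_Y(wL)$ is globally generated at $y$, hence also at the generic point of $V$. We obtain $G\in|wL|$ with $V\not\subseteq\Supp G$ and $\ord_yG\geq wi\delta$. But then $\frac1wG\in\mathcal D_i$, which contradicts $V\subseteq B_i$.

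\smallskip\noindent\emph{Step 3: comparison of volumes.}
Put $t=(i+1)\delta\leq e\delta$. For $l$ sufficiently divisible, let $\fb_l$ be the base ideal of the linear series $H^0(Y,\fm_y^{tl}\otimes\cO_Y(lL))$. Its zero locus is $B_{i+1}$, so $\fb_l\cO_{Y,V}$ is primary to the maximal ideal. By Step 2 its Hilbert--Samuel multiplicity is at least $(l/r)^{e-j}$.

On the blowup of $\fb_l$ write $lL=P_l+Q_l$, where $Q_l$ is the exceptional Cartier divisor and $P_l$ is globally generated. As $P_l$ and $L$ are nef,
\[
(lL)^e-P_l^e=\sum_{u=0}^{e-1}Q_l\cdot P_l^{\,u}\cdot(lL)^{e-1-u}\ \geq\ Q_l\cdot P_l^{\,e-j-1}\cdot(lL)^j .
\]
Every component of $Q_l$ contributes nonnegatively to the last product. Those that map onto $V$ contribute $l^j(L^j\cdot V)$ times the multiplicity of $\fb_l\cO_{Y,V}$. Hence
\[
P_l^e/l^e\leq L^e-r^{-(e-j)}(L^j\cdot V).
\]
By Fujita approximation, which holds in characteristic $p$ \cite{Tak07}, the left side tends to $\vol(\pi^*L-tQ)$ as $l$ becomes more divisible. Comparing with \eqref{eq.vol} gives $L^j\cdot V\leq t^er^{e-j}$. Since $L^j\cdot V$ is a positive integer and $j\geq1$, we get \eqref{eq.goal}.
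\end{proof}

\subsection{General points of base loci}
We return to Setting \ref{setting2} and put
\[
h_0=4\cdot7^{n-1}n^{3n-2}a,\qquad h_i=(2n+1)^ih_0 .
\]
Since $2n+1\le 3n$ and $12\cdot21^n\leq256^n$, we have
\begin{equation}\label{eq.const}
7n\,h_{n+1}\leq12\cdot21^nn^{4n}a\leq c_na .
\end{equation}

\begin{proposition}\label{prop.generic}
Let $h\geq h_0$ and $f_1,\dots,f_r\in H^0(X,\cO_X(hL))$. Let $Z$ be an irreducible component of $X_\fm\cap V(f_1,\dots,f_r)$ that is not contained in $V(\tau_0)$. Then the closed points $z\in Z$ with $\eps(L;z)\geq1/h$ are dense in $Z$.
\end{proposition}
\begin{proof}
Otherwise there is a nonempty open set $Z^\circ\subseteq Z$ with $\eps(L;z)<1/h$ for all closed $z\in Z^\circ$. We may assume that $Z^\circ$ misses $V(\tau_0)$ and the other components. For such $z$, a curve through $\bar z$ that is not contained in $Z_{\bar k}$ satisfies \eqref{eq.curve}, because some $f_i$ does not vanish on it. Therefore $e=\dim Z\geq1$, and $\eps(L;z)$ is computed by the curves in $Z_{\bar k}$.

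Let $\sigma\leq1/h$ be the supremum of $\eps(L;z)$ over the closed points of $Z^\circ$. Choose $z\in Z^\circ$ with $n/\eps(L;z)<n/\sigma+1$. Theorem \ref{thm.subadj} applies at $z$ with
\[
b=a+nh+\lfloor n/\sigma\rfloor+2 .
\]
By Lemma \ref{lem.geometric} we get a pair $(Y,\Theta)$ with $2bL-K_Y-\Theta$ nef, where $Y$ is the normalization of a component of $(Z_{\bar k})_{\mathrm{red}}$.

Let $y\in Y$ be a general closed point. It is smooth, lies outside $\Supp\Theta$, and maps to a point $z'\in Z^\circ$. Moreover $Y\to(Z_{\bar k})_{\mathrm{red}}$ is an open immersion near $y$. Hence $\eps:=\eps(L|_Y;y)$ equals $\eps(L;z')$, so $\eps\leq\sigma$ and $\eps<1/h$. Using $h\geq4a$ we find
\[
(2b+1)\eps\leq(2a+5+2nh)\sigma+2n\leq4n+2 .
\]
Thus $e+(2b+1)\eps\leq7n$, and Proposition \ref{prop.smooth} gives
\[
1\leq n^{2n-1}(7n)^{n-1}\eps<7^{n-1}n^{3n-2}/h<1,
\]
a contradiction.
\end{proof}

\subsection{Arbitrary points}

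\begin{theorem}\label{thm.bound}
In Setting \ref{setting2} the following hold.
\begin{enumerate}
\item If $\tau_0=\cO_X$, then $h_{n+1}L$ is globally generated.
\item If $k$ is perfect and $x$ is a closed point lying on no curve in $X_\fm\cap V(\tau_0)$, then $\eps(L;x)\geq1/h_n$.
\end{enumerate}
In particular $\eps(L;x)\geq7n/(c_na)$, at every closed point in case \textup{(a)} and at the given point in case \textup{(b)}.
\end{theorem}
\begin{proof}
Put $N_i=h_{i+1}L-K_X-\Delta_0$. This is the sum of a nef divisor and $(h_{i+1}-a)L$, and $h_{i+1}-a>2nh_i$. So $N_i$ is ample and
\begin{equation}\label{eq.step}
\eps(L;z)\geq1/h_i\quad\Longrightarrow\quad\eps(N_i;z)>2n .
\end{equation}

(a) Let $W_i=X_\fm\cap\Bs|h_iL|$, so that $W_{i+1}\subseteq W_i$. By Proposition \ref{prop.generic}, each component of $W_i$ contains a closed point $z$ with $\eps(L;z)\geq1/h_i$. By \eqref{eq.step} and Theorem C, $z\notin W_{i+1}$. So the dimension of $W_i$ drops at each step as long as $W_i\ne\emptyset$, and $W_{n+1}=\emptyset$. A closed subset of $X$ that misses $X_\fm$ is empty, which proves (a).

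(b) Base change along a finite \'etale local extension of $R$ preserves test ideals \cite[Proposition 4.22]{HLS} and Seshadri constants. As $k$ is perfect, we may therefore assume that $x$ is $k$-rational. This time let $W_i\subseteq X_\fm$ be the common zero locus of $H^0(X,\fm_x\otimes\cO_X(h_iL))$. Again $W_{i+1}\subseteq W_i$.

Let $Z\ni x$ be a component of $W_i$ of positive dimension. By hypothesis $Z\not\subseteq V(\tau_0)$. Proposition \ref{prop.generic} gives two distinct closed points $z,z'\in Z\setminus V(\tau_0)$ at which the Seshadri constant of $L$ is at least $1/h_i$. Choose a finite \'etale local extension $S$ of $R$ such that there are rational points of $X_S$ above $z$ and $z'$. By \eqref{eq.step} and Theorem \ref{thm.seshadri}(c), the sections of $h_{i+1}L$ on $X_S$ take arbitrary values at these two points. Vanishing at $x$ is at most one linear condition. Hence some element of $H^0(X,\fm_x\otimes\cO_X(h_{i+1}L))\otimes_RS$ is nonzero at one of the two points, and $Z\not\subseteq W_{i+1}$.

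It follows that $\dim_xW_i$ drops at each step until it is zero, so $x$ is an isolated point of $W_n$. Now \eqref{eq.curve} applies with $h=h_n$ to every curve through $\bar x$.

The last assertion follows from \eqref{eq.const}.
\end{proof}

\section{Effective global generation and applications}

\begin{proof}[Proof of Theorems A and B]
The divisor $N=M+mL-K_X-\Delta$ is ample. At the closed points in question, Theorem \ref{thm.bound} gives $\eps(N;x)\geq m\,\eps(L;x)\geq7n$. So Theorem C proves Theorem B. It also proves Theorem A(a), since every point of $X$ specializes to a closed point.

For Theorem A(b), let $h=h_{n+1}$ and $H=hL$. Then $H$ is globally generated and $H-K_X-\Delta_0$ is ample. In this situation the proof of \cite[Theorem 6.1]{HLS} shows that the multiplication maps
\[
\B(X,\Delta_0,\cO_X(jH))\otimes H^0(X,\cO_X(H))\longrightarrow\B(X,\Delta_0,\cO_X((j+1)H))
\]
are surjective for $j\geq n+1$. For $j$ large and divisible, $jH$ is very ample, and $\B(X,\Delta_0,\cO_X(jH))=H^0(X,\cO_X(jH))$ by \cite[Proposition 4.7]{HLS}, because $\tau_0=\cO_X$. So the sections of $jH$ are spanned by products of one section of $(n+1)H$ with sections of $H$. The embedding given by $|jH|$ therefore factors through the product of the morphisms given by $|(n+1)H|$ and $|H|$. That product is thus a closed immersion, and $(n+2)H$ is very ample.

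If $m\geq c_na$, then $m'=m-(n+2)h\geq(n+1)h>a+nh$ by \eqref{eq.const}. So $m'L$ is globally generated by Theorem C, and $mL=(n+2)H+m'L$ is very ample.
\end{proof}

\subsection{The rationality theorem}
The first step below is a standard threshold argument; compare \cite{PS14}.

\begin{proof}[Proof of Corollary D]
Write $K=K_X+\Delta_0$ and $c=c_n/7+1<c_n$. Let $B$ be an ample Cartier divisor with $B-K$ nef. We claim that $K+cB$ is nef. By Theorem \ref{thm.bound}, $\eps(B;x)\geq7n/c_n$ at every closed point. Let $s\geq0$ be minimal with $K+sB$ nef, and let $w=\lfloor(r-1)s+c_n/7\rfloor+1$. Then
\[
(rK+wB)-K=(r-1)(K+sB)+\big(w-(r-1)s\big)B
\]
is ample, and all its Seshadri constants exceed $n$. By Theorem C, $rK+wB$ is globally generated, hence nef. Thus $rs\leq w\leq(r-1)s+c$, which proves the claim.

Let $u,v$ be positive integers with $r\mid u$ and $v>ut$. The claim applies to $B=uK+vL$, so $(1+cu)K+cvL$ is nef. This means that $cv\geq(1+cu)t$, that is,
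\[
t\leq c\,(v-ut).
\]
Taking $u=r$ and $v=\lfloor rt\rfloor+1$ gives $t\leq c$. If $t$ were irrational, $v-ut$ could be made arbitrarily small, which is impossible. If $rt=v_0/u_0>0$ in lowest terms, we can arrange that $v-ut=1/u_0$, and then $v_0=rtu_0\leq rc$.

Finally, if $r=1$, then $B=K+c_nL$ is an ample Cartier divisor and $B-K$ is nef.
\end{proof}

\subsection{Necessity of the hypotheses}

\begin{example}\label{ex.sharp}
Fix $m\geq1$ and an algebraically closed field of characteristic $p$. By \cite[Theorem 1.2]{GZZ22} there are a smooth projective surface $S$ and an ample divisor $A$ such that $|K_S+(m+4)A|$ has a base point. The divisor $B=K_S+4A$ is ample by Mori's cone theorem \cite{Mor82}.

Let $R$ be the completion of $\bigoplus_{i\geq0}H^0(S,\cO_S(iB))$ at the irrelevant ideal. Let $X$ be the base change to $R$ of $\Spec_S\bigoplus_{i\geq0}\cO_S(iB)$. Then $X$ is regular, integral and projective over $R$. Its reduced closed fiber is the zero section $S$, so $n=2$, and $S|_S\sim-B$. The pullback $L$ of $A$ to $X$ is ample.

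Put $\Delta=\Delta_0=(2-\delta)S$ with $\delta>0$ small and rational. By adjunction,
\[
-(K_X+\Delta)|_S\sim_\bQ-K_S+(1-\delta)B=4A-\delta B,
\]
which is ample. So we may take $a=1$ and $M=0$. By \cite[Lemma 4.8, Proposition 4.24]{HLS} we have $\tau_+(\cO_X,\Delta)=\cO_X(-S)$. Hence
\[
\big(\tau_+(\cO_X,\Delta)\otimes\cO_X(mL)\big)\big|_S\cong\cO_S(K_S+(m+4)A).
\]
Thus $\tau_+(\cO_X,\Delta)\otimes\cO_X(mL)$ is not generated even by all of its global sections.
\end{example}

\begin{remark}
The surfaces of \cite{GZZ22} themselves, with $\Delta=\Delta_0=0$ and $M=K_S$, show that the bound in Theorem A(a) must depend on $a$. In Theorem A(b), linear growth in $a$ is optimal. Indeed, let $L$ be a general point on a smooth curve of genus $g\geq2$. Then we may take $a=2g-2$, and $(2g-1)L$ is very ample only if it is not of the form $K+P$. Replacing $L$ by a degree one divisor with $(2g-1)L\sim K+P$ gives an example in which $|(a+1)L|$ has a base point.
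\end{remark}

\section{Further questions}

\subsection{The size of the constant}
We do not claim that $c_n$ is close to optimal. Our argument loses a factor $n^{O(n)}$ in Proposition \ref{prop.smooth} and another in Theorem \ref{thm.bound}. Can $c_n$ be replaced by a polynomial in $n$?

\subsection{Imperfect residue fields}
Theorems A and C hold for every residue field of characteristic $p$. In Theorem B, perfectness is used only to make closed points rational by an \'etale base change. We do not know whether it can be dropped.

\subsection{Nef divisors}
Koll\'ar's theorem applies to any nef $L$ with $aL-K_X-\Delta_0$ nef and big. Our method needs positive Seshadri constants, and we have no effective bound in that generality.

\end{document}
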